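\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\eone}{{\bf e}_1}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

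\begin{document}

\title{No algebraic rate in the inviscid limit for\\ $3$D Navier-Stokes flows over a flat wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional Navier-Stokes equations above a flat no-slip wall, near a constant Euler flow. For any $\beta\in(0,\frac12)$ and any $N$ we construct smooth bounded solutions, with forces of size $\nu^N$ in $C^N$, which start at distance $\nu^{(1-\beta)/2}$ from the Euler flow in $L^2$ and develop a boundary layer of thickness $\nu^\beta$. Their wall friction and energy dissipation are also of order $\nu^\beta$, where Prandtl's theory predicts $\nu^{1/2}$. Hence the inviscid limit obeys no estimate with an algebraic rate. The construction also shows that, under such forces, the Doering-Constantin bound for plane Couette flow cannot be improved by any power of the Reynolds number. The proof relies on a self-sustaining cycle of planar waves, rolls and streaks, constructed to arbitrary order and repeated at every scale of the layer.
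\end{abstract}

\section{Introduction}

It is not known how solutions of the Navier-Stokes equations
\begin{equation}\label{NS}
\pa_t u^\nu+u^\nu\cdot\na u^\nu+\na p^\nu-\nu\Delta u^\nu=f^\nu,\qquad \dv u^\nu=0\quad\text{in }\Omega,\qquad u^\nu|_{\pa\Omega}=0
\end{equation}
behave near the wall when $\nu\to0$. Suppose that the data and forces converge to those of a smooth Euler solution $u^0$. By Kato's theorem \cite{Kat}, $u^\nu$ converges to $u^0$ in $L^\infty_tL^2$ exactly when the dissipation $\nu\iint|\na u^\nu|^2$ tends to zero. The central quantity is therefore the size of this dissipation, or of the wall friction which feeds it.

Prandtl's theory predicts a layer of thickness $\sqrt\nu$, friction and dissipation of order $\sqrt\nu$, and $\|u^\nu-u^0\|_{L^2}\sim\nu^{1/4}$. This was proved for analytic data by Sammartino and Caflisch \cite{SaCa}, and later for data which are analytic or irrotational near the wall \cite{Mae,KVW}. G\'erard-Varet, Maekawa and Masmoudi \cite{GMM1} went below analytic regularity: they showed that monotone concave shear layers are stable under Gevrey perturbations. See \cite{CWZ} for a refinement and \cite{GMM2} for general concave expansions.

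For rougher perturbations Prandtl's expansion is unstable. This is due to Grenier \cite{Gre} for profiles with an inviscid instability, and to Grenier, Guo and Nguyen \cite{GGN}, at the linear level, for concave ones. With forces of size $\nu^N$, Grenier and Nguyen \cite{GN} reached an instability of order one in $L^\infty$. Secondary instabilities are studied in \cite{BG}, and three-dimensional ones in \cite{LMWZ}. In these works the disturbance is followed for a short time and stays below the energy of the Prandtl layer. They leave open whether Prandtl's \emph{orders of magnitude} survive.

The general upper bounds are far from these orders of magnitude. Vasseur and Yang \cite{VY} bound the limiting distance from $u^\nu$ to $u^0$ by a constant depending on $u^0$. Doering and Constantin \cite{DC} bound the dissipation in plane Couette flow by a constant independent of $\nu$; see also \cite{Bus}. Experiments on smooth walls suggest that these bounds are sharp up to logarithms \cite{SG}, and we refer to \cite{QE,CB} for recent discussions. Velocity fields which nearly saturate related transport bounds have been designed \cite{TD}, but they need large forces to solve the momentum equation.

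The goal of this paper is to determine the exponent. We show that in three dimensions, if forces of size $\nu^N$ are allowed, no positive power of $\nu$ bounds the friction, the dissipation, or the distance to the Euler flow. This happens already for a flat wall and a constant Euler flow.

\section{Statement of the main result}

Let $\Omega=\{(x,y,z)\in\T\times\R_+\times\T\}$, with $\T=\R/2\pi\mathbb Z$, and let $u^0=\eone=(1,0,0)$.

\begin{thm}\label{thm.main}
Let $\beta\in(0,\frac12)$ and $N\in\N$. For all sufficiently small $\nu$ there are a smooth force $f^\nu$, supported in $\{0<y<1\}$, and a smooth solution $u^\nu$ of \eqref{NS} on $[0,1]$, with $u^\nu-\eone\in C([0,1];H^k(\Omega))$ for all $k$, such that
\begin{equation}\label{main.1}
\|f^\nu\|_{C^N([0,1]\times\Omega)}\le\nu^N,\qquad \|u^\nu\|_{L^\infty}\le2,
\end{equation}
and, for all $t\in[0,1]$,
\begin{gather}
C^{-1}(\nu^{1-\beta}+\nu^\beta t)\le\|u^\nu(t)-\eone\|_{L^2(\Omega)}^2\le C(\nu^{1-\beta}+\nu^\beta t),\label{main.2}\\
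\nu\,\pa_yu^\nu|_{y=0}=\nu^\beta(1+o(1))\,\eone,\qquad \nu\|\na u^\nu(t)\|_{L^2(\Omega)}^2\ge C^{-1}\nu^\beta.\label{main.3}
\end{gather}
Here $C$ is a universal constant, and $o(1)$ is uniform in $(t,x,z)$ as $\nu\to0$.
\end{thm}

The initial distance $\nu^{(1-\beta)/2}$ is much smaller than the size $\nu^{1/4}$ of a Prandtl layer, while the final distance is $\nu^{\beta/2}$. Taking $\beta<a/2$ gives the following.

\begin{cor}\label{cor.rate}
There are no $a>0$, $N\in\N$ and $C>0$ such that the estimate
\[
\sup_{0\le t\le1}\|u^\nu(t)-\eone\|_{L^2}\le C\big(\nu+\|u^\nu(0)-\eone\|_{L^2}+\|f^\nu\|_{H^N((0,1)\times\Omega)}\big)^a
\]
holds for all $\nu\in(0,1)$ and all smooth solutions of \eqref{NS} with $|u^\nu|\le2$.
\end{cor}

The construction also applies to plane Couette flow, for all times.

\begin{thm}\label{thm.couette}
Replace $\Omega$ by $\T\times(0,1)\times\T$, with $u^\nu=0$ at $y=0$ and $u^\nu=\eone$ at $y=1$. Let $\beta\in(0,\frac12)$ and $N\in\N$. For all sufficiently small $\nu$ there is a smooth solution on $[0,\infty)$, with $|u^\nu|\le2$ and $\|f^\nu\|_{C^N([0,\infty)\times\Omega)}\le\nu^N$, which satisfies \eqref{main.3} for all $t\ge0$.
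\end{thm}

\begin{rem}
(i) By a diagonal argument one may take forces which are $O(\nu^\infty)$ in every $C^N$, with friction and dissipation $\nu^{o(1)}$. In view of \cite{DC,VY}, the exponent $0$ is optimal.

(ii) By weak-strong uniqueness, $u^\nu$ is the only Leray solution with its data and force.

(iii) The force is not zero, and the initial data depend on $\nu$. They converge to $\eone$ in $L^2$, not in a smooth topology. We do not disprove the inviscid limit itself, since for fixed $\beta$ our solutions do converge.
\end{rem}

Let us describe the mechanism. Seen from close by, a monotone shear flow is the Couette flow $y\eone$. This flow is linearly stable, so a force of size $\nu^N$ has no effect unless the perturbation carries its own amplifier. We build one from three effects.
\begin{itemize}
\item A planar wave with vorticity $\eps F(y)\cos(x-(t-t_j)y)$ has very small velocity, except near $t=t_j$. Around that time it induces a potential flow outside its support. We call this event an \emph{Orr burst}.
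\item Outside the support, the burst causes no net vertical displacement. But it turns a \emph{streak} (an $x$-velocity oscillating fast in $z$) into a \emph{roll} (a $y$-velocity oscillating in the same way) which is $\eps^2$ times smaller. In a time $T$ the roll lifts up a new streak. If $T=\eps^{-3}$, a train of $n$ bursts thus amplifies a seed by $\eps^{-n}$.
\item The envelope of the seed is free. We choose it so that the Reynolds stress of the final streak erases used waves, writes the next train, and moves momentum towards the wall. Viscosity then removes the streak.
\end{itemize}
This cycle can be repeated indefinitely, and can travel and change its size. We send such cycles back and forth at all distances from the wall between $\nu^{1-\beta}$ and $\nu^\beta$.

The ingredients have a long history. The first effect is due to Orr \cite{Orr}, and we treat it in the sheared variables familiar from \cite{BM}. Lift-up goes back to \cite{EP}. The production of rolls by a planar wave is the mechanism of Craik and Leibovich \cite{CL,Cra}, and our amplitude equation is that of short-wave stability theory \cite{LH}. Cycles of waves, rolls and streaks are the basis of \cite{HS,Wal}, and a hierarchy of wall layers appears in \cite{Bus}. Prescribing a Reynolds stress by oscillations comes from convex integration \cite{DLS}. Letting the flow amplify waves seeded by a very small force is an idea from the forced blow-up constructions \cite{CMZ,OAI}; the second also uses the stress of pulses which grow and are then damped by viscosity. Our contribution is the closed cycle in a linearly stable flow, and its assembly across scales. The proofs use no result from these works.

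Section \ref{sec.form} states the local result, Theorem \ref{thm.chain}. Section \ref{sec.burst} constructs a single burst. Section \ref{sec.linear} contains the linear analysis, and Section \ref{sec.nonlinear} the nonlinear iteration. Theorems \ref{thm.main} and \ref{thm.couette} are proved in Section \ref{sec.mean}.

\section{Formulation in local variables}\label{sec.form}

Fix $\beta$ and set
\begin{equation}\label{param}
\tau=\nu^\beta=\delta^{897},\quad \eps=\delta^9,\quad T=\eps^{-3},\quad \eta=T^{-10},\quad R=(\log\nu)^2,
\end{equation}
so that $\tau=\delta^6T^{-3}\eta^3$. We ignore powers of $R$. Thus $A\lesssim B$ means $|A|\le CR^CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. The constant $C$ is independent of $\nu$ and of the cycle considered. It may depend on $\beta$, $N$, the number of derivatives and the step of an iteration. All iterations are finite, and $\nu$ is chosen small at the end. A function is \emph{negligible} if all its derivatives are $O(\delta^M)$ for every $M$. Note that $e^{-cR}$ is negligible for $c>0$.

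Fix an integer $n$. A \emph{cycle} is given by a starting time $t^i$, a height $y^i$, a length $\lambda_i$ with $\lambda_i^{-1}\in\N$, and a shear rate $S_i$. Its \emph{local variables} are
\[
\big(S_i(t-t^i),\ x/\lambda_i,\ (y-y^i)/\lambda_i,\ z/\lambda_i\big),
\]
and we denote them again by $(t,x,y,z)$. The unit of velocity is $S_i\lambda_i$, and the viscosity becomes $\hat\nu=\nu/(S_i\lambda_i^2)$. The cycle occupies the local times $0\le t\le(n+R)T$. A \emph{chain} is a sequence of cycles, each starting when the previous one ends.

We are given a chain, a smooth function $U(t,y)$ with $|U|\le2$ in the original units, and functions $\Theta_i(y)$, called impulses, whose local unit is $S_i\lambda_i^2$. We assume the following.
\begin{itemize}
\item[(H1)] $\lambda_{i+1}/\lambda_i-1\lesssim\delta$ and $S_{i+1}/S_i-1\lesssim\delta$. If $|i-i'|\in\{1,2\}$, then $2.9\le|y^{i'}-y^i|/\lambda_i\le6.1$. Moreover $\nu^2\le\lambda_i\le1$, $\nu\le S_i\le\nu^{-1}$ and $\hat\nu\le T^{-10}$.
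\item[(H2)] In local variables, for $|y|\le3R$, $|t|\le3RT$, $k\ge1$ and $l\ge0$,
\[
\pa_y^l(\pa_yU-1)\lesssim\delta,\qquad \pa_t^k\pa_y^lU\lesssim T^{-2-k}.
\]
\item[(H3)] In local variables $\Theta_i=T^{-2}\alpha_i^2a_i(y)^2$, with $\frac12\delta^4\le\alpha_i\le\delta^3$. The function $a_i$ is supported in $B=\{1\le|y|\le8\}$, $\pa_y^la_i\lesssim1$ for all $l$, and $a_i\approx1$ on $\{2\le|y|\le7\}$.
\end{itemize}
The first cycle, and the last one if there is one, are called \emph{empty}. For them (H3) is replaced by $\Theta_i=0$. Fix $\varphi\in C_c^\infty(0,1)$ of integral one, and set $\varphi_i(t)=S_iT^{-1}\varphi(S_i(t-t^i)/T)$ in the original variables.

\begin{thm}\label{thm.chain}
For each $N$ there is $n$ such that, under {\rm(H1)--(H3)}, there are a smooth divergence-free field $u'$, periodic in $(x,z)$, and functions $G_i(y)$ with the following properties.

{\rm(i)} In local variables $G_i$, and $u'$ during cycle $i$, are supported in $\{|y|\le2R\}$. They satisfy $u'\lesssim\eps$ and $\pa_y^lG_i\lesssim\delta^9T^{-2}$ for all $l$.

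{\rm(ii)} In the original variables, $U\eone+u'$ solves the Navier-Stokes equations with force
\[
\Big(\pa_tU-\nu\pa_y^2U-\pa_y\sum_i\varphi_i(\Theta_i+G_i)\Big)\eone+f'.
\]
Here $f'$ is supported in the same strips as $u'$, and $\|f'\|_{C^N}\le\nu^{N+1}$ outside the empty cycles.

{\rm(iii)} The functions $G_i$ are determined by $U$ and $(a_i)$ through a fixed rule. If $U$ and $(a_i)$ depend smoothly on a parameter, and the upper bounds in {\rm(H2), (H3)} also hold for the derivative in this parameter, then so does the bound on $G_i$.
\end{thm}

In words, a chain exerts prescribed impulses of Reynolds stress on the mean flow, up to smaller errors $G_i$.

In Sections \ref{sec.burst}--\ref{sec.nonlinear} we use local variables. The operators $\na$, $\dv$, $\Delta$ act on $(x,y)$ only, $\na^\perp=(\pa_y,-\pa_x)$, and $\curl F=\pa_yF_1-\pa_xF_2$. If a parameter is present as in (iii), every upper bound is understood to include the first derivative in it. That derivative is estimated in the same way as a derivative in $y$.

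\section{The Orr burst}\label{sec.burst}

In a non-empty cycle let $V(y)=U(0,y)$. By (H2), $V'-1\lesssim\delta$ and $U-V\lesssim T^{-2}$, with all derivatives. For $1\le j\le n$ set
\[
t_j=jT,\qquad y_j=\frac j{2n},\qquad c_j=V(y_j).
\]
The interval $\{|y-y_j|\le\frac1{8n}\}$ is the $j$-th \emph{core}, and $\{|t-t_j|\le T/3\}$ is its \emph{window}. In this section we consider one core. After a translation and a Galilean change, $t_j=y_j=c_j=0$. We put $\theta^0=x-tV(y)$.

\subsection{Narrow functions}

A \emph{slow cutoff} is a function $\zeta(t)$ with $\zeta^{(k)}\lesssim T^{-k}$, supported in an interval of length $\lesssim T$. Let $F(t,y)$ have all its derivatives bounded by powers of $\delta^{-1}$. We say that $F$ has \emph{bandwidth} $\gamma'$ if, for every slow cutoff and all $k,l$, the Fourier transform in time satisfies
\[
\omega^k\pa_y^l\widehat{\zeta F}(\omega,y)=O(\delta^\infty)\quad\text{uniformly in }|\omega|\ge\gamma'.
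\]
Functions which vary on the time scale $T$, such as $U$, have arbitrarily small bandwidth. Bandwidths add under products. They are unchanged by differentiation and by integration in $y$. Multiplying a function supported in $\{|y|\le\gamma''\}$ by $e^{iktV}$ adds at most $2|k|\gamma''$. Finally, if $\pa_tF+\mu F=G$ with $\mu\ge0$, then $F$ has the bandwidth of $G$. Indeed
$(i\omega+\mu)\widehat{\zeta F}=\widehat{\zeta G}+\widehat{\zeta'F}$, and each iteration of this identity gains a factor $T^{-1}$.

Let $\gamma>0$ be a small constant. A function is \emph{narrow} if it has bandwidth $C\gamma$, and \emph{thin} if it is supported within $C\gamma$ of the centre of a core. These constants $C$, and the degrees of all trigonometric polynomials below, grow along the construction. They depend only on $n$ and on the number of steps, not on $\gamma$. Once $n$ and the number of steps are fixed, we choose $\gamma$ so that all of them satisfy $C\gamma\le1/(100n)$.

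We write $F\in\cO(w)$ if $F$ is narrow and all its derivatives are $\lesssim w\,e^{-|y|/2}$. The symbol $\se$ stands for $\langle t\rangle^{-M}$, and a bound containing $\se$ is required for every $M$. We cut functions off to $\{|y|\le R\}$, and functions in $\cO(\se)$ to the window, without further mention. This causes negligible errors, and all equations below are solved up to negligible errors.

\begin{lem}\label{lem.solve}
Let $k,l$ be nonzero integers.

{\rm(i)} If $g\in\cO(\se)$ has bandwidth $\gamma'$, then on $\{|y|\ge3\gamma'\}$ the equation $(\pa_t+ilV)F=g$ has a solution $F\in\cO(\se)$. It is computed separately for each $y$.

{\rm(ii)} If $g\in\cO(\se)$, then $\Delta^{-1}(ge^{ilx})=\tilde ge^{ilx}$ with $\tilde g\in\cO(\se)$.

{\rm(iii)} If $F\in\cO(\langle t\rangle^p)$ is thin, then $\Delta^{-1}(Fe^{ik\theta^0})=\phi\,e^{ik\theta^0}+g\,e^{ikx}$, where $\phi\in\cO(\langle t\rangle^{p-2})$ is thin and $g\in\cO(\se)$.
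\end{lem}

\begin{proof}
(i) Multiply $\hat g$ by $\zeta_0(\omega/\gamma')/(i\omega+ilV)$, where $\zeta_0\in C_c^\infty(-2,2)$ equals one on $[-1,1]$. Since $|lV|\ge\frac52\gamma'$, this is a convolution in time with a Schwartz kernel.

(ii) Use the Green function $-e^{-|l||y-y'|}/(2|l|)$.

(iii) Let $\Psi$ be the decaying solution of $(\pa_y^2-k^2)\Psi=Fe^{-iktV}$. It is narrow, by the Green formula. We have
\[
e^{iktV}(\pa_y^2-k^2)e^{-iktV}=-k^2t^2V'^2+tL_1+L_2,
\]
where $L_1,L_2$ are differential operators independent of $t$. For $|t|\ge1$ and any $M$, an expansion in powers of $1/t$ gives an approximate solution $e^{-iktV}\phi_M$ with error $\lesssim|t|^{-M}$. The function $\phi_M$ is supported in the support of $F$, and all its derivatives are $\lesssim|t|^{p-2}$. The Green formula bounds the remainder by $|t|^{-M}e^{-|y|}$, with a loss of one power of $t$ for each derivative. For $|t|\le1$ the Green formula applies directly. Now take a thin cutoff $\zeta_1(y)$ equal to one on the support of $F$, and set $\phi=\zeta_1e^{iktV}\Psi$ and $g=(1-\zeta_1)\Psi$.
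\end{proof}

\subsection{Construction of the burst}

Let $\sB^p$ be the class of real functions on $\{|t|\le T\}$ which are finite sums of terms $Fe^{ik\theta^0}$, with $F\in\cO(\langle t\rangle^{-p})$ thin, and of terms $ge^{ilx}$, with $g\in\cO(\se)$. Here $k,l\in\mathbb Z$. Denote the average in $x$ by $[\,\cdot\,]$, and set
\[
\cE_0(\psi)=(\pa_t+V\pa_x+\na^\perp\psi\cdot\na)\Delta\psi-V''\pa_x\psi,\qquad
\cM_0(\psi)=\pa_t[\psi]-[\pa_x\psi\,\pa_y\psi].
\]
Then $[\cE_0]=\pa_y^2\cM_0$. The words even and odd refer to the symmetry $(t,x)\mapsto(-t,-x)$.

\begin{prop}\label{prop.burst}
There is an even $\psi_j\in\eps\sB^2$ with $\cE_0-[\cE_0]\in T^{-3}\sB^2$ and $\cM_0\in T^{-3}\sB^3$. Let $D$ be the material derivative of the flow $V\eone+\na^\perp\psi_j$, and let $A$ be its gradient, so that $A_{12}$ is the $y$-derivative of its first component. On $\{\frac1{4n}\le|y|\le10\}$ the following holds.

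{\rm(i)} For each $H_0(y)\in\cO(1)$ there is $H\in\cO(\eps\se)$ with $D(H_0+H)\in\cO(T^{-2}\se)$.

{\rm(ii)} There are $r\in\cO(\eps\se)$ and $K(t,y)\in\cO(\eps^2\se)$ such that
\begin{equation}\label{riccati}
Dr+A_{21}+(A_{22}-A_{11})r-A_{12}r^2=K+\cO(\eps^3\se),\qquad \int K\dd t\ge c\eps^2,
\end{equation}
with $c>0$ independent of $\nu$. Here $H$ and $r$ are trigonometric polynomials in $x$.
\end{prop}

\begin{proof}
Fix a nonzero $F_0\in C_c^\infty(-\gamma,\gamma)$ and start from $\psi=\eps\Delta^{-1}(F_0\cos\theta^0)$. It is even, and lies in $\eps\sB^2$ by Lemma \ref{lem.solve}. For $\psi,\tilde\psi\in\sB^2$ we have
\[
\Delta\psi\in\sB^0,\qquad\na^\perp\psi\cdot\na\Delta\tilde\psi\in\sB^2,\qquad \pa_x\psi\,\pa_y\tilde\psi\in\sB^3,\qquad V''\pa_x\psi\in\delta\sB^2.
\]
The second statement holds because a Jacobian has the same form in the variables $(\theta^0,y)$ as in $(x,y)$. Hence $\cE_0-[\cE_0]\in\kappa\sB^2$ and $\cM_0\in\kappa\sB^3$ with $\kappa=\delta\eps$. Both are odd.

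We now improve $\kappa$ to $\delta\kappa$. We first solve $(\pa_t+V\pa_x)\omega=[\cE_0]-\cE_0$ in $\kappa\sB^0$. For a term $Fe^{ik\theta^0}$ we integrate $F$ from $t=0$. A term $ge^{ilx}$ is split by a thin cutoff. Its inner part is rewritten as $(e^{iltV}g)e^{il\theta^0}$, and its outer part is treated by Lemma \ref{lem.solve} (i). Then $\Delta^{-1}\omega\in\kappa\sB^2$, and we add its even part to $\psi$. We also subtract $\int_{-T}^t\cM_0$, which is even and lies in $\kappa\sB^2$ because $\cM_0$ is odd. Every new error contains $V''$ or a factor from $\eps\sB^2$, so it is smaller by $\delta$. Finitely many steps give $\psi_j$.

In the region of (i) and (ii) we have $\psi_j\in\cO(\eps\se)$, and Lemma \ref{lem.solve} (i) applies.

(i) Start from $H=0$, and suppose that $H$ is even and $D(H_0+H)\in\cO(\eps^m\se)$. This error is odd. We remove its nonzero Fourier modes by Lemma \ref{lem.solve} (i). Its average is odd in $t$, so it has a primitive in $\cO(\eps^m\se)$, which we subtract. After taking even parts, the error is in $\cO(\eps^{m+1}\se)$. We stop at $m=6$.

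(ii) Since $[A_{21}]=0$, we can solve $(\pa_t+V\pa_x)r_1=-A_{21}$. With $r=r_1$, the left side of \eqref{riccati} is, up to $\cO(\eps^3\se)$,
\begin{equation}\label{kick}
\na^\perp\psi_j\cdot\na r_1-2A_{11}r_1-V'r_1^2.
\end{equation}
Let $K$ be the average of \eqref{kick}. We remove its other modes by adding to $r_1$ a term in $\cO(\eps^2\se)$.

To compute $\int K\dd t$ with an error $\lesssim\delta\eps^2$, we may take $V=y$ and keep only the first approximation of $\psi_j$. For $y>\gamma$ this is
\[
-\frac\eps2\int e^cF_0(c)\,e^{-y}\cos(x-ct)\dd c.
\]
For the single wave $e^{-y}\cos X$, with $X=x-ct$, the velocity is $e^{-y}(-\cos X,\sin X)$. Moreover $A_{11}=e^{-y}\sin X$, $A_{21}=e^{-y}\cos X$ and $r_1=-e^{-y}\sin X/(y-c)$. So \eqref{kick} equals
\[
e^{-2y}\Big(\frac{1}{y-c}+\frac{\sin^2X}{(y-c)^2}+\frac{2\sin^2X}{y-c}-\frac{\sin^2X}{(y-c)^2}\Big),
\]
whose average is $2e^{-2y}/(y-c)$. The case $y<-\gamma$ follows from the symmetry $(x,y)\mapsto(-x,-y)$. By Plancherel's theorem in $t$, the leading term of $\int K\dd t$ is
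\[
\pi\eps^2\int\frac{e^{-2|y-c|}}{|y-c|}F_0(c)^2\dd c>0.\qedhere
\]
\end{proof}

\section{Linear analysis along a chain}\label{sec.linear}

\subsection{Phases and profiles}

A core of cycle $i$ is \emph{alive} during cycles $i-1$, $i$ and $i+1$. It is \emph{active} in its own window, and \emph{dormant} for the rest of its life. By (H1), the cores alive during cycle $i$ are disjoint. Those of cycle $i$ do not meet $B$, and those of cycles $i\pm1$ lie in $\{2\le|y|\le7\}$.

In each cycle put
\[
\varpi(t)=\sum_{j=1}^n\langle t-t_j\rangle^{-1},\qquad \se=\varpi^M,
\]
where again $M$ is arbitrary. On a living core let $\Lambda=\langle t-t_*\rangle$, where $t_*$ is the centre of its window. Elsewhere let $\Lambda=T$. Then
\begin{equation}\label{weights}
T^{-1}\lesssim\varpi\lesssim1,\qquad \int_{\rm cycle}\varpi\dd t\lesssim1,\qquad \varpi^{-1}\lesssim\Lambda\lesssim T.
\end{equation}
On the active core $\Lambda\approx\varpi^{-1}$. Everywhere else $\Lambda\approx T$.

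Let $\zeta_j$ be a slow cutoff supported in the $j$-th window and equal to one for $|t-t_j|\le T/4$. Set
\[
\psi^b=\sum_j\zeta_j\psi_j,\qquad D=\pa_t+(U\eone+\na^\perp\psi^b)\cdot\na.
\]
We use three phases.
\begin{itemize}
\item In the $j$-th window, $\chi=x-c_j(t-t_j)$.
\item On a living core, in the variables of its own cycle, $\theta^0=x-(t-t_j)V(y)$ and $\theta=\theta^0-(t-t_j)H$. In the window of any other core, $H$ is given by Proposition \ref{prop.burst} (i) for that burst, with $H_0=V-c_j$. At all other times $H=0$.
\item In each cycle, $Z=z/\ell$. We choose $\ell$ so that $(\ell\lambda_i)^{-1}\in\N$ and $\mu:=\hat\nu/\ell^2\in[T^{-1},2T^{-1}]$. In particular $\ell^2\le T^{-9}$.
\end{itemize}
On a dormant core $D\theta=U-V+\pa_y\psi^b-H-(t-t_j)D(V+H)$. Therefore
\begin{equation}\label{phase}
D\theta\in\cO(\eps\varpi),\qquad \na\theta-\na\theta^0\in\cO(\eps\Lambda\se).
\end{equation}

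A \emph{profile} is a real finite sum $\sum F_{klp}(t,y)e^{i(k\theta+l\chi+pZ)}$ with narrow coefficients. Terms with $k\ne0$ are thin, and compactly supported in the life of their core. Terms with $l\ne0$ are supported in the windows. A profile belongs to $\cO(w)$ if its coefficients are in $\cO(w)$, and in $\cO(w\se)$ when $l\neq0$.

The derivatives $\pa_t,\pa_x,\pa_y$ act on profiles by the chain rule, and they commute. We write $\pa_t^\circ,\pa_y^\circ$ for derivatives of the coefficients alone, and set
\[
D_0=\pa_t^\circ+(V-c_j)\pa_\chi.
\]
By \eqref{phase},
\begin{equation}\label{rules}
\pa_y\cO(w)\subset\cO(\Lambda w),\qquad \pa_x\cO(w)\subset\cO((1+\eps\Lambda\se)w)\subset\cO(\Lambda\varpi w).
\end{equation}
On profiles independent of $\theta$, $\pa_y$ costs nothing and $\pa_x$ gains a factor $\se$.

On the active core $\chi=\theta+(t-t_j)(V-c_j)$, and we identify profiles which agree under this relation. There $D_0=\pa_t+V\pa_x$. In a thin term we may eliminate $\chi$ without changing the class, since $\se$ absorbs powers of $t-t_j$. The \emph{mean} $[F](t,y)$ of a profile independent of $Z$ is its average in $x$ on the active core, and its average in $(\theta,\chi)$ elsewhere. It commutes with $\pa_t$ and $\pa_y$, and $[\pa_xF]=0$.

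\subsection{The equations}

The unknowns are a scalar profile $\psi$ independent of $Z$, and a profile $v=(v_1,v_2)$ which is even and of zero average in $Z$. An overline denotes the average in $Z$. We set
\[
\Psi=\psi^b+\psi,\qquad \bar u=U\eone+\na^\perp\Psi,\qquad W=-\pa_Z^{-1}\dv v,\qquad u'=(\na^\perp\Psi+v,\ \ell W).
\]
Then $u'$ is divergence-free. The third momentum equation is odd in $Z$, and holds exactly with the pressure
\[
q=-\ell^2\pa_Z^{-1}\big(\pa_t+(\bar u+v)\cdot\na+W\pa_Z-\mu\pa_Z^2-\hat\nu\Delta\big)W.
\]
The part of the first two equations which oscillates in $Z$ has the residual
\[
\cF=(\pa_t+\bar u\cdot\na-\mu\pa_Z^2-\hat\nu\Delta)v+v\cdot\na\bar u+\na q+v\cdot\na v+W\pa_Zv-\dv\overline{v\otimes v}.
\]
From their average in $Z$ we subtract $(\pa_tU-\hat\nu\pa_y^2U)\eone$ and take the curl. This gives
\[
\cE=(\pa_t+\bar u\cdot\na-\hat\nu\Delta)\Delta\Psi-\pa_y^2U\,\pa_x\Psi+\curl\dv\overline{v\otimes v}.
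\]
We have $[\cE]=\pa_y^2\cM$, where
\[
\cM=(\pa_t-\hat\nu\pa_y^2)[\Psi]+[\,\overline{v_1v_2}-\pa_x\Psi\,\pa_y\Psi\,].
\]
We call $\cP=(\cE-[\cE],\cM)$ the \emph{planar residual}. Our aim is to make $\cF$ and $\cP+(0,\sum\varphi_i(\Theta_i+G_i))$ small.

Let $\sX$ be the class of profiles in $\cO(T^{-2})$ which are independent of $Z$. Let $\sY$ be the class of pairs $(E,M)$ such that
\[
[E]=0,\qquad E\in\cO(T^{-2}\Lambda^2\varpi),\qquad M(t,y)\in\cO(T^{-2}\varpi),
\]
and such that the terms of $E$ with $k=0$ are in $\cO(T^{-2}\varpi)$.

For $v$ we need weights which follow the amplification. Let $P_1$ be the continuous function which is constant for $t\le t_1$ and satisfies, with $t_{n+1}=\infty$,
\[
P_1(t)=P_1(t_j)\big(1+\eps^2(t-t_j)\big)\ \text{ for }t_j\le t\le t_{j+1},\qquad P_1(t_n)=\eps T^{-1}.
\]
Let $P_2=P_1'+(T^{-1}+\eps^2\se)P_1$. Since $T=\eps^{-3}$, we have $P_1(t_j)\approx\eps^{n+1-j}T^{-1}$ and
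\begin{equation}\label{P}
P_1\lesssim T^{-1},\quad P_2\lesssim T^{-2},\quad P_1\se\lesssim\eps T^{-1}\se,\quad T^{-1}P_1\le P_2\lesssim\min(\eps^2,\varpi)P_1.
\end{equation}
Also $P_k(t')\lesssim P_k(t)$ for $t'\le t$. On $B$ let $r$ and $K=\sum K_j$ be the sums, over the windows of the cycle, of the functions in Proposition \ref{prop.burst} (ii). For a planar vector $v$ put
\[
v_2^*=v_2-rv_1.
\]
Let $\sV$ be the class of profiles $v$ as above, supported in $B$ and in local times $t\ge T/4$, with
\[
v_1\in\cO(P_1e^{-t/T}),\qquad v_2^*\in\cO(P_2e^{-t/T}).
\]
Such profiles are negligible at the end of the cycle, where we cut them off. The class $\varpi\sV$ has an extra factor $\varpi$ in both bounds. In the components $(v_1,v_2^*)$ we define
\[
Lv=(D_0-\mu\pa_Z^2)(v_1,v_2^*)+(V'v_2^*,\,Kv_1).
\]

\begin{lem}\label{lem.structure}
We have
\begin{align*}
\cP&=\cP^b+\big(D_0\Delta(\psi-[\psi]),\,\pa_t[\psi]\big)+\cP_1(\psi)+\cP_2(\psi,\psi)+\cP_3(v,v),\\
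\cF&=Lv+\cF_1(v)+\cF_2(\psi,v)+\cF_3(v,v).
\end{align*}
Here $\cP^b\in\eps\sY$. The maps $\cP_1:\sX\to\delta\sY$ and $\cF_1:\sV\to\eps\varpi\sV$ are linear. The maps $\cP_2,\cP_3$ are symmetric bilinear with values in $\sY$, and $\cF_2,\cF_3$ are bilinear with values in $\varpi\sV$, for arguments in $\sX$ and $\sV$.
\end{lem}

\begin{proof}
\emph{Quadratic planar terms.} A symmetric stress $\cT$ contributes $[\cT_{12}]$ to $\cM$, and contributes
\begin{equation}\label{curldiv}
\curl\dv\cT=\pa_x\pa_y(\cT_{11}-\cT_{22})+(\pa_y^2-\pa_x^2)\cT_{12}
\end{equation}
to $\cE$. By \eqref{rules} and the sentence after it, the contribution to $\cP$ is in $\sY$ if
\begin{equation}\label{stress}
\cT\in\cO(T^{-2}),\qquad \cT_{12}\in\cO(T^{-2}\varpi).
\end{equation}
By \eqref{rules} and \eqref{P}, the fields $w=\na^\perp\psi$ with $\psi\in\sX$, and $w=v\in\sV$, satisfy
\begin{equation}\label{fields}
w_1\in\cO(T^{-1}),\qquad w_2\in\cO(T^{-2}+\eps T^{-1}\se).
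\end{equation}
So their symmetric products satisfy \eqref{stress}. This settles $\cP_2$ and $\cP_3$.

\emph{Linear planar terms.} The term $\pa_y^2U\,\pa_x\psi$ contributes to $\delta\sY$. So do the terms containing $\hat\nu$ or $U-V$, since $\hat\nu\le T^{-10}$ and $U-V\lesssim T^{-2}$. It remains to consider the interaction with $\psi^b$.

On the active core the components of $\na^\perp\psi^b$ are in $\cO(\eps\Lambda^{-1})$ and $\cO(\eps\Lambda^{-2})$. Those of $\na^\perp\psi$ are in $\cO(T^{-2}\Lambda)$ and $\cO(T^{-2})$. Their symmetric product satisfies \eqref{stress} with an extra factor $\eps$.

Off the active core, $\psi^b\in\cO(\eps\se)$ is independent of $\theta$. By \eqref{phase},
\begin{equation}\label{D}
D=D_0+\cO(\eps\varpi)\pa_\chi+\cO(\eps\varpi)\pa_y^\circ+\cO(\eps\varpi)\pa_\theta,
\end{equation}
with coefficients independent of $\theta$, for which no decay in $y$ is claimed. Now $\Delta\psi\in\cO(T^{-2}\Lambda^2)$, and its terms with $k=0$ are in $\cO(T^{-2})$. Hence $(D-D_0)\Delta\psi$ and $\na^\perp\psi\cdot\na\Delta\psi^b$ contribute to $\eps\sY$. Only the terms of $\psi$ with $k=0$ enter the mean stress, which is in $\cO(\eps T^{-2}\se)$.

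\emph{The term $\cP^b$.} The residuals of Proposition \ref{prop.burst} are in $\eps\sY$, and so are the terms containing $\hat\nu$ or $U-V$. The errors due to $\zeta_j$ are negligible off the core. On the core they occur where $\Lambda\approx T$. They are in $\cO(\eps T^{-1})$ for $\cE$ and in $\cO(\eps T^{-3})$ for $\cM$, as required.

\emph{Linear terms in $\cF$.} Let $A=\na(U\eone+\na^\perp\psi^b)$. The components $(\,\cdot\,)_1$ and $(\,\cdot\,)_2^*$ of $Dv+Av$ are
\begin{gather*}
Dv_1+(A_{11}+rA_{12})v_1+A_{12}v_2^*,\\
Dv_2^*+\big(Dr+A_{21}+(A_{22}-A_{11})r-A_{12}r^2\big)v_1+(A_{22}-rA_{12})v_2^*.
\end{gather*}
By \eqref{riccati}, \eqref{P} and \eqref{D}, $Dv+Av-\mu\pa_Z^2v-Lv\in\eps\varpi\sV$. The term $\hat\nu\Delta v$, and the linear and bilinear parts of $\na q$, are in $\cO(T^{-7}P_1e^{-t/T})$, because $\ell^2\le T^{-9}$. This class is contained in $\eps\varpi\sV$.

\emph{Bilinear terms in $\cF$.} By \eqref{fields}, the transport operators $w\cdot\na$ and $W\pa_Z$ have coefficients in $\cO(T^{-1})$ for $\pa_\chi,\pa_y^\circ$, and in $\cO(\varpi)$ for $\pa_\theta,\pa_Z$. They map $\sV$ to $\varpi\sV$. Indeed $r$ is independent of $(\theta,Z)$, and the term in which $r$ is differentiated is $\lesssim T^{-1}\eps\se P_1\lesssim\varpi P_2$. Here and below we omit the factor $e^{-t/T}$.

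Finally, consider $v\cdot\na\na^\perp\psi$. The coefficients of $v\cdot\na$ are in $\cO(TP_2+\eps TP_1\se)$. By \eqref{fields}, the first component is $\lesssim P_2+\eps P_1\se\lesssim\varpi P_1$. The starred second component is
\[
\lesssim(P_2+\eps P_1\se)(T^{-1}+\eps\se)\lesssim\varpi P_2.\qedhere
\]
\end{proof}

\subsection{Amplification of rolls and streaks}

\begin{prop}\label{prop.streak}
{\rm(i)} For each $F\in\varpi\sV$ there is $v\in\sV$ with $Lv-F\in\eps\varpi\sV$.

{\rm(ii)} In each non-empty cycle there is a vector profile $b(t,y,\chi)$ on $B$ with the following properties. For every $a(y,\theta)\in\cO(1)$ supported in $B$, we have $ab\cos Z\in\sV$, and $L(ab\cos Z)$ is the sum of a term in $\eps\varpi\sV$ and a term in $\cO(\eps^n)$, called a seed. With $s=t-t_n$,
\begin{equation}\label{b}
\begin{aligned}
b_1+T^{-2}V's\,e^{-\mu s}\,1_{s>0}&\lesssim\eps T^{-1},\\
b_2-T^{-2}e^{-\mu s}\,1_{s>0}&\lesssim\eps T^{-2}+\eps^2T^{-1}\se,
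\end{aligned}
\end{equation}
and the same bounds hold for all derivatives in $(y,\chi)$.
\end{prop}

\begin{proof}
(i) For the terms with $l\ne0$ we solve $D_0v_1=F_1$, and then $D_0v_2^*=F_2^*-Kv_1$, by Lemma \ref{lem.solve} (i). The omitted terms $V'v_2^*$ and $\mu\pa_Z^2v$ are in $\eps\varpi\sV$ by \eqref{P}.

For the terms with $l=0$ write $L=L_0+\sum_j\mathcal K_j$, where $\mathcal K_jv=(0,K_jv_1)$. Let $L_0^{-1}$ be the forward solution operator, which integrates first the equation for $v_2^*$ and then the one for $v_1$. It maps $\varpi\sV$ to $\sV$. This follows from $\mu\ge T^{-1}$, $\int\varpi\lesssim1$, $P_2\lesssim\varpi P_1$ and the monotonicity of the weights. Also $\mathcal K_j$ maps $\sV$ to $\varpi\sV$. Put $v^{(0)}=L_0^{-1}F$ and
\begin{equation}\label{product}
v^{(j)}=v^{(j-1)}-L_0^{-1}\mathcal K_jv^{(j-1)},\qquad1\le j\le n.
\end{equation}
Then $v^{(n)}\in\sV$ and $Lv^{(n)}-F=\sum_j\mathcal K_j(v^{(n)}-v^{(j-1)})$. In the $j$-th window $v^{(n)}=v^{(j)}$, and the first component of $v^{(j)}-v^{(j-1)}$ is $\lesssim\eps^2P_1(t_j)\langle t-t_j\rangle$. So the error is in $\eps^2\varpi\sV$.

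(ii) Apply \eqref{product} to $v^{(0)}=\zeta(t)e^{-\mu t}(1,0)\cos Z$, where $\zeta$ rises slowly from $0$ at $T/4$ to $1$ at $T/2$. We drop the common factor $e^{-\mu t}\cos Z$. After the $j$-th window, the second component of $v^{(j)}$ is a function $\mathsf q_j(y)$, and the first is affine in $t$ with slope $-V'\mathsf q_j$. Let $\mathsf p_j(y)$ be the first component of $v^{(j-1)}$ at $t_j$. Then $\mathsf p_1=1$, $\mathsf q_0=0$, and
\[
\mathsf q_j+\mathsf p_j\int K_j\dd t\lesssim|\mathsf q_{j-1}|,\qquad
\mathsf p_{j+1}+TV'\mathsf q_j\lesssim|\mathsf p_j|+|\mathsf q_{j-1}|.
\]
By \eqref{riccati} and induction, $\mathsf p_j\approx\eps^{1-j}$ and $-\mathsf q_j\approx\eps^{3-j}$, with the same upper bounds for the derivatives. We multiply $v^{(n)}$ by $e^{\mu t_n}/(T^2\mathsf q_n)$ and call the result $b\cos Z$. This factor has size $\eps^{n+3}\approx P_1(t_1)$, so the normalized $v^{(0)}$ obeys the bounds of $\sV$, and the argument of (i) applies. The only further error comes from $\zeta'$, and is the seed. The operator $L$ commutes with multiplication by $a(y,\theta)$.

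The bounds \eqref{b} follow from the normalization, from \eqref{P}, and from the bounds $P_1\lesssim\eps T^{-1}$ and $P_2\lesssim T^{-2}(\eps+\se)$ for $t\le t_n$.
\end{proof}

In cycle $i$ we write $\alpha=\alpha_i$ and define the main streak by
\begin{equation}\label{v0}
v^0=a^0b\cos Z\in\alpha\sV,\qquad a^0(y)=\mu T\,(8/V')^{1/2}\alpha\,a_i(y).
\end{equation}
Since $\int_0^\infty se^{-2\mu s}\dd s=(2\mu)^{-2}$, \eqref{b} gives
\begin{equation}\label{impulse}
-\int\big[\,\overline{v_1^0v_2^0}\,\big]\dd t=\Theta_i+\cO(\eps\alpha^2T^{-2}).
\end{equation}

\subsection{Control of the planar waves}

Let $(E,0)\in\sY$. In each window take a thin cutoff which equals one on the terms of the active core with $k\ne0$, and wherever $|y-y_j|$ is at most three times the bandwidth of $E$. We eliminate $\chi$ from the part of $E$ selected by this cutoff. Since $[E]=0$, we obtain
\[
E=E^{\rm res}+E^{\rm non}.
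\]
The terms of $E^{\rm res}$ have $k\ne0$ and $l=0$. Those of $E^{\rm non}$ have $l\ne0$, and Lemma \ref{lem.solve} (i) applies to them. For each core we define two \emph{moments}
\[
m^\pm(y,\theta)=\int_{\pm(t-t_*)>0}E^{\rm res}\dd t\in\cO(1),
\]
where the coefficients are integrated at fixed $\theta$.

\begin{prop}\label{prop.planar}
If all moments of $E$ are in $\cO(\delta)$, there is $\psi\in\sX$ with $[\psi]=0$ and $(D_0\Delta\psi-E,0)\in\delta\sY$.
\end{prop}

\begin{proof}
From $E$ we subtract $m^\pm$ times slow bumps of unit integral, placed in the next and in the previous cycle. This changes $E$ by a term in $\delta\sY$, so we may assume $m^\pm=0$.

On each core let $\omega=\int_{t_*}^tE^{\rm res}$. It is compactly supported in the life of the core, and lies in $\cO(T^{-2}\Lambda^2)$ by \eqref{weights}. We apply Lemma \ref{lem.solve} (iii) in the variables of the cycle of this core, and replace $\theta^0$ by $\theta$. This gives $\psi\in\sX$. In the window of the core $\Delta\psi=\omega$. At other times the terms $g$ of that lemma are negligible, and $\Delta\psi-\omega\in\cO(\eps\se)$ by \eqref{phase}.

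Next we solve $D_0\omega=E^{\rm non}$ by Lemma \ref{lem.solve} (i). The terms of $\omega$ with $k=0$ are in $\cO(T^{-2}\se)$, and we invert $\Delta$ on them by Lemma \ref{lem.solve} (ii). The terms with $k\ne0$ lie on dormant cores, where $|\pa_y\theta^0|\approx T$. We divide them by $-(k\pa_y\theta^0)^2$. Again $\psi\in\sX$ and $\Delta\psi-\omega\in\cO(\eps\se)$.

In both cases the error lies on dormant cores and has only terms with $k\ne0$. So its image under $D_0$ is in $\eps\sY$.
\end{proof}

The next lemma says that a streak can write or erase any planar wave on a dormant core.

\begin{lem}\label{lem.control}
Let cycle $i$ be non-empty, and consider a core of cycle $i\pm1$. Let $m(y,\theta)\in\cO(1)$ be thin and of zero average in $\theta$. Then there is a thin $a(y,\theta)\in\cO(\alpha^{-1})$ such that the first component $E$ of $2\cP_3(v^0,ab\cos Z)$, which is supported on this core during cycle $i$, satisfies
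\[
\int E^{\rm res}\dd t=m+\cO(\delta).
\]
\end{lem}

\begin{proof}
Take $a$ of zero average in $\theta$. Then $E=\curl\dv\cT$ with $\cT=a^0a\,b\otimes b$. By \eqref{P}, the terms of \eqref{curldiv} which contain a factor $\se$ are $\lesssim T^2P_1^2\se\lesssim\eps^2\se$. In the other terms we use \eqref{b}. With $s_*=t_*-t_n$, (H1) and (H2) give
\[
\pa_x\theta^0-1\lesssim\delta,\qquad \pa_y\theta^0+(s-s_*)\lesssim\delta T.
\]
The leading terms are $\pa_x\theta^0\pa_y\theta^0\,\pa_\theta^2\cT_{11}$ and $(\pa_y\theta^0)^2\pa_\theta^2\cT_{12}$. Hence, up to $\cO(\delta)$,
\begin{align*}
\int E^{\rm res}\dd t&=-a^0\,\pa_\theta^2a\;T^{-4}\int_0^\infty s(s-s_*)(2s-s_*)e^{-2\mu s}\dd s\\
&=-a^0\,\pa_\theta^2a\;\frac{(2\mu s_*-3)^2+3}{(2\mu T)^4}.
\end{align*}
The last factor is bounded below, whatever the sign of $s_*$. By (H3), $a^0\approx\alpha$ on the core. So we can solve for $a$.
\end{proof}

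\section{Nonlinear iteration}\label{sec.nonlinear}

\begin{proof}[Proof of Theorem \ref{thm.chain}]
We set aside negligible errors, seeds, and certain errors supported in the empty cycles. We show that for each $m\ge9$ there are
\[
\psi\in\delta^6\sX,\qquad v\in v^0+\delta^9\alpha^{-1}\sV,\qquad G_i\in\cO(\delta^9T^{-2})
\]
such that the remaining residuals satisfy
\begin{equation}\label{induction}
\cP+\Big(0,\sum_i\varphi_i(\Theta_i+G_i)\Big)\in\delta^m\sY,\qquad \cF\in\delta^m\alpha^{-1}\varpi\sV.
\end{equation}
We use Lemma \ref{lem.structure} throughout, together with
\[
\alpha^3\le\delta^9,\qquad \delta^9\alpha^{-2}\le4\delta.
\]

\emph{The mean step.} A second component $M\in\cO(\kappa T^{-2}\varpi)$ can always be removed as follows. Write $M=\sum M_i$ with a slow partition of unity in time, whose $i$-th function is supported within $T/8$ of cycle $i$. Add $-\int M_i\dd t$ to the coefficient of $\varphi_i$, and add
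\[
-\sum_i\int_{-\infty}^t\Big(M_i-\varphi_i\int M_i\Big)\dd t'\in\kappa\sX
\]
to $\psi$. Each term of this sum has compact support in time.

\emph{The case $m=9$.} Take $v=v^0$ and $\psi=0$. The stress $\overline{v^0\otimes v^0}$ is independent of $\theta$, and its terms with $l\ne0$ are in $\cO(\eps^2T^{-2}\se)$. Its mean component is in $\cO(\delta^6T^{-2}\varpi)$, and we remove it by the mean step, taking for $M_i$ the stress of cycle $i$. By \eqref{impulse}, the coefficient of $\varphi_i$ is $\Theta_i+G_i$ with $G_i\in\cO(\delta^9T^{-2})$.

The new $\psi\in\delta^6\sX$ depends only on $(t,y)$. So $\pa_y^2U\,\pa_x\psi=0$, and by the proof of Lemma \ref{lem.structure} all other terms of $\cP_1(\psi)$ gain a factor $\eps$. Since $\cP^b\in\delta^9\sY$, the first statement in \eqref{induction} holds. The second holds because $\cF\in\alpha(\eps+\delta^6+\alpha)\varpi\sV$.

\emph{From $m$ to $m+1$.} A change of $v$ in $\delta^m\alpha^{-1}\sV$ changes $\cF-Lv$ by a term in $\delta^{m+1}\alpha^{-1}\varpi\sV$. It changes $\cP$ by $2\cP_3(v^0,\cdot)\in\delta^m\sY$, up to $\delta^{m+1}\sY$. A change of $\psi$ in $\delta^m\sX$ changes $\cF$ by a term in $\delta^m\alpha\varpi\sV$, and changes $\cP_1+\cP_2$ by a term in $\delta^{m+1}\sY$. We proceed in four steps.

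1. By Proposition \ref{prop.streak} (i) we correct $v$ so that $\cF$ is of order $m+1$. The planar residual is still of order $m$. Let $E$ be its first component.

2. For each core of each cycle $i$, we apply Lemma \ref{lem.control} in cycle $i+1$ to cancel the moment $m^+$ of $E$, and in cycle $i-1$ to cancel $m^-$. The moments are then in $\cO(\delta^{m+1})$. By Proposition \ref{prop.streak} (ii), $\cF$ is still of order $m+1$, apart from new seeds. If cycle $i\pm1$ is empty, we instead subtract from $E$ the moment times a slow bump in that cycle, and set this error aside.

3. By Proposition \ref{prop.planar} we correct $\psi$ so that $E$ is of order $m+1$.

4. We apply the mean step with $\kappa=\delta^m$.

This proves \eqref{induction} for $m+1$.

\emph{Conclusion.} We evaluate the profiles at their phases and return to the original variables. By (H1), each derivative costs at most $\nu^{-3}$, up to powers of $R$, and the change of units costs at most $\nu^{-2}$. Choose $m$ and $n$ so that $\delta^m+\eps^n\le\nu^{5N+10}$, and then choose $\gamma$. Outside the empty cycles, $\cF$ is then $O(\nu^{N+2})$ in $C^N$.

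Let $F$ be the $Z$-average of the momentum residual without pressure, minus the explicit force in (ii). It is compactly supported in $y$, and
\[
\curl F=\cE-[\cE]+\pa_y^2\Big(\cM+\sum\varphi_i(\Theta_i+G_i)\Big)=O(\nu^{N+2})\quad\text{in }C^N.
\]
Let $f_1$ be the true average of $F_1$ in $x$. It is the compactly supported primitive of the average of $\curl F$, so it is small. Let $f_2=-\pa_x^{-1}(\curl F-\pa_yf_1)$. Then $F-(f_1,f_2)$ has no curl and no circulation around $\T$, so it is a gradient. This proves (ii).

The bounds in (i) are contained in the definitions of the classes. For (iii), note that $U$ enters the coefficients of the profiles only through $\pa_yU$, $U-V$ and $V-c_j$. The cutoffs depend only on $\gamma$ and on the step. So the $G_i$ are obtained from $U$ and $(a_i)$ by a fixed finite sequence of the operations above, whose estimates include the derivative in the parameter.
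\end{proof}

\section{Construction of the boundary layer}\label{sec.mean}

We return to the original variables. By Theorem \ref{thm.chain}, it remains to place chains in the layer and to solve
\begin{equation}\label{meaneq}
\pa_tU-\nu\pa_y^2U=\pa_y\sum_i\varphi_i(\Theta_i+G_i),\qquad U|_{y=0}=0,
\end{equation}
up to a small error. The difficulty is that $G_i$ depends on $U$, and does not vanish at the edges of the region where impulses are available. At those edges it will be absorbed by viscosity.

\subsection{The target profile}

Let $y_0=\nu/\tau$ and $t_0=y_0/\tau$. In \emph{wall units}, lengths are divided by $y_0$, times by $t_0$ and stresses by $\tau$. The viscosity in \eqref{meaneq} then equals one.

Fix smooth functions $F_-$ on $\R_+$ and $F_+$ on $\R$, with positive derivatives, both equal to $\frac14-1/\log s$ for large $s$. We require that
\begin{itemize}
\item $F_-$ is concave, $F_-(s)=s$ for $s\le\frac18$, and $F_-'<1$ for $s>\frac18$;
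\item $\log F_+$ is concave, $F_+(s)=\frac18e^{2(s-1)}$ for $s\le1$, and $F_+'<2F_+$ for $s>1$.
\end{itemize}
Let $\Xi$ be smooth and nondecreasing, with $\Xi=0$ on $(-\infty,\frac13]$ and $\Xi(1-s)=1-\Xi(s)$. In wall units, for $t\ge-2$, set $h=h_0+2t$, where $h_0$ is a large constant, and
\begin{equation}\label{target}
U^*=\big(1-\Xi(y/h)\big)F_-(y)+\Xi(y/h)\big(1-F_+(h-y)\big).
\end{equation}
Then $\pa_yU^*>0$ and $\pa_tU^*\le0$. By the symmetry of $\Xi$,
\[
\int_0^h(1-U^*)\dd y=\frac h2+\int_0^h\big(1-\Xi(s/h)\big)(F_+-F_-)(s)\dd s,
\]
and the last integral does not depend on $h$. Hence $\int_0^\infty\pa_tU^*\dd y=-1$. It follows that $\pa_tU^*-\pa_y^2U^*=\pa_y\sigma$, where
\[
\sigma=1-\pa_yU^*+\int_0^y\pa_tU^*=-\pa_yU^*-\int_y^\infty\pa_tU^*.
\]
For $y\le h/3$ we have $\sigma=1-F_-'(y)$. For $y\ge2h/3$ we have $\sigma=(2F_+-F_+')(h-y)$. Both are nondecreasing functions of their argument. In between, $1\ge\sigma\ge2F_+(h/3)-C/h\ge\frac18$.

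We go back to the original units, in which $h=h_0y_0+2\tau t$, and put $d=\min(y,h-y)$. The stress $\sigma$ is supported in $\{d\ge y_0/8\}$, and $\sigma\ge c\tau$ where $d\ge2y_0$. On $\{d\ge y_0/10\}$,
\begin{equation}\label{Ustar}
\frac c{Rd}\le\pa_yU^*\le\frac Cd,\qquad |\pa_t^k\pa_y^lU^*|+\tau^{-1}|\pa_t^k\pa_y^l\sigma|\le C_{kl}\,\tau^kd^{-k-l}.
\end{equation}
The set $\{\sigma\ge\delta^2\tau\}$ is an interval $[y_-,y_+(t)]$, and $y_-$ and $h-y_+$ are constant in time.

\subsection{Placement of the chains}

Let $J=\lceil R\rceil$. Let $\xi(t,\cdot)$ be the affine function of $\log\frac y{h-y}$ which maps $[y_-,y_+]$ increasingly onto $[0,J]$. Then $cd/R\le\pa y/\pa\xi\le Cd$. The function $d$ varies by a bounded factor on bounded intervals of $\xi$, and the level curves of $\xi$ move with speed $\lesssim\tau$.

For $0\le j<J$ let $d_j(t)$ be the value of $d$ at $\xi=j$. Let $\tilde\xi_j(t)$ move back and forth in $[\max(0,j-\frac14),\,j+1]$ with speed $R^{-4}\eta/(Td_j)$. To prevent collisions, set
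\[
\xi_0=\tilde\xi_0,\qquad \xi_j=\max\big(\tilde\xi_j,\ \tilde\xi_{j-1}+\tfrac1{10}\big).
\]
Then $\xi_j-\xi_{j-1}\ge\frac1{10}$. Let $Y_j(t)$ be the height at which $\xi=\xi_j(t)$.

Put $\mathcal L(d)=R^5Td/\eta$, and consider a time interval of length comparable to $\mathcal L(d_j)$. On it the level curves of $\xi$ move by much less than $\eta d_j$, by \eqref{param}. The point $\tilde\xi_j$ makes about $R$ round trips. If $j\ge1$, then $\tilde\xi_j\le j$ for a fraction $\frac15+o(1)$ of the time, whereas $\tilde\xi_{j-1}>j-\frac1{10}$ for a fraction at most $\frac1{10}+o(1)$. So $\xi_j\le j$ at some time. Consequently, on such an interval,
\begin{itemize}
\item[(a)] $\xi_j$ takes every value in $[j,j+1]$;
\item[(b)] $Y_j$ spends a time $\lesssim Td_j$ within $CR\eta d_j$ of any given height.
\end{itemize}

The $j$-th chain starts at time $-t_0$ and stops after time $2$. Given $t^i$, define
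\[
\lambda_i^{-1}=\Big\lceil\frac1{\eta\,d(t^i,Y_j(t^i))}\Big\rceil,\qquad y^i=Y_j(t^i)+3\lambda_i\,(i\bmod3),\qquad S_i=\pa_yU^*(t^i,y^i).
\]
A cycle lasts between $cRTd$ and $CR^2Td$. During this time $Y_j$ moves by at most $CR^{-2}\lambda_i$. Also $\hat\nu\lesssim\tau/\eta^2\le T^{-13}$. Thus (H1) holds. At any time the strips $\{|y-y^i|\le2R\lambda_i\}$ of different chains are disjoint, and they lie in $\{d\ge y_0/9\}$.

From now on $i$ runs over the cycles of all chains. Fix $\omega\in C_c^\infty(-2,2)$, nonnegative and equal to one on $[-1,1]$. Fix a smooth $\rho\ge0$ supported in $B$ and equal to one on $\{2\le|y|\le7\}$. Set
\[
\omega_i(t)=\omega\Big(\frac{t-t^i}{\mathcal L(d(t^i,y^i))}\Big),\qquad \bar\omega_i=\frac{\omega_i}{\int\omega_i},\qquad \rho_i(y)=\rho\Big(\frac{y-y^i}{\lambda_i}\Big),\qquad \Pi=\sum_i\omega_i\rho_i^2,
\]
with $\rho_i=0$ for empty cycles. By (b), each point $(t,y)$ belongs to $\lesssim1$ of the boxes ${\rm supp}\,\omega_i\times\{|y-y^i|\le2R\lambda_i\}$. By (a),
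\begin{equation}\label{cover}
\Pi\ge1\quad\text{for }y_-\le y\le y_+,\ \ -t_0/2\le t\le3/2.
\end{equation}
Indeed, such a height is within $\lambda_i/10$ of some $Y_j$ during three consecutive cycles with $\omega_i(t)=1$, and $\rho_i(y)=1$ for one of them. Let $\tilde\Pi=\Pi+\omega(2\Pi)$. Then $\tilde\Pi\ge\frac12$, and $\tilde\Pi=\Pi$ where $\Pi\ge1$.

\subsection{The linear problem for the mean flow}

Write $F\in\cS(w)$ if $(Td)^k(\eta d)^l\pa_t^k\pa_y^lF\lesssim w$ on $\{d\ge y_0/10\}$ for all $k,l$. The natural size of an impulse is
\[
\mathsf m=\tau Td/\eta=\delta^6T^{-2}\eta^2d.
\]
Since $\nu/d\le10\tau$, we have
\begin{equation}\label{visc}
\nu\pa_y^2\,\cS(\mathsf m)\subset\cS(\delta^6\tau).
\end{equation}

We pass between impulses and stresses by two linear operations. Let $G=(G_i)$, where $G_i(y)\in\cS(\mathsf m)$ on the $i$-th box and is supported in the $i$-th strip. Then
\begin{equation}\label{Qa}
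\sum_i\varphi_iG_i=\bar G+\pa_tQ_a[G],\qquad \bar G=\sum_i\bar\omega_iG_i,\qquad Q_a[G]=\sum_iG_i\int_{-\infty}^t(\varphi_i-\bar\omega_i).
\end{equation}
Conversely, for $g\in\cS(\tau)$ put $\Theta_i[g]=\rho_i^2\int g\,\omega_i\tilde\Pi^{-1}\dd t$. Then
\begin{equation}\label{Qb}
\sum_i\varphi_i\Theta_i[g]=g\,\frac\Pi{\tilde\Pi}+\pa_tQ_b[g],\qquad Q_b[g]=\sum_i\int_{-\infty}^t\Big(\varphi_i\Theta_i[g]-\frac{g\,\omega_i\rho_i^2}{\tilde\Pi}\Big).
\end{equation}
Every term in these sums is supported in its box. By the bound on the overlap, $\bar G\in\cS(\tau)$ and $Q_a,Q_b\in\cS(\mathsf m)$. The edges are treated by the following lemma, which is proved in the appendix.

\begin{lem}\label{lem.heat}
Let $g\in\cS(\tau)$ be supported in $\{d\ge y_0/9,\ t\ge-t_0/2\}$. There are smooth $Q_c$ and $g'$, linear in $g$, such that
\[
\pa_tQ_c-\nu\pa_y^2Q_c=g+g',\qquad \pa_yQ_c|_{y=0}=0.
\]
Here $g'\in\cS(\tau)$ is supported in $\{d\ge2y_0\}$, $\pa_y^2Q_c\in\cS(1/d)$ and $\pa_tQ_c\in\cS(\tau)$. For all $y\ge0$,
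\[
|\pa_yQ_c|+y_0|\pa_y^2Q_c|\lesssim\min\big(1,e^{(h-y)/y_0}\big),
\]
and all derivatives of $Q_c$ decay exponentially as $y\to\infty$.
\end{lem}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\mathbb X$ be the class of pairs $X=(g,G)$, with $g$ as in Lemma \ref{lem.heat} and $G$ as in \eqref{Qa}. For $X\in\delta^2\mathbb X$ set
\[
\Theta_i=\Theta_i[\sigma+g'],\qquad Q=Q_a[G]+Q_b[\sigma+g']+Q_c,\qquad U=U^*+\pa_yQ.
\]

We check the hypotheses of Theorem \ref{thm.chain}. We have $\pa_y^2Q\in\cS(\delta^2/d)$ and $\pa_tQ\in\cS(\tau/\eta)$. In local variables the second bound gives $\pa_t^k\pa_y^l(U-U^*)\lesssim\tau\eta^{-3}T^{1-k}=\delta^6T^{-2-k}$ for $k\ge1$. Together with \eqref{Ustar}, this proves (H2).

On the $i$-th box $\sigma$ varies by $\lesssim\eta\tau$, and $\sigma\ge\frac12\delta^2\tau$. Moreover $g'\in\cS(\delta^2\tau)$ is supported where $\sigma\ge c\tau$. Hence $\Theta_i/(S_i\lambda_i^2)$ is $\rho_i^2$ times a positive function of size $\delta^6T^{-2}\sigma/\tau$, with the same bound on its local derivatives. This is (H3), with $\alpha_i=\delta^3(\sigma(t^i,y^i)/\tau)^{1/2}$.

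So Theorem \ref{thm.chain} applies to each chain, and produces errors $\hat G_i\in\cS(\delta^3\mathsf m)$. Let $\zeta(t)$ equal one on $[0,1]$ and vanish outside $(-t_0/2,3/2)$, varying on the scale $t_0$ on the left and on the scale $1$ on the right. Define $\Phi(X)=(\hat g,\hat G)$, where
\[
\hat g=\zeta\Big(\sum_i\bar\omega_i\hat G_i+\sigma\big(\Pi/\tilde\Pi-1\big)+\nu\pa_y^2(Q_a+Q_b)\Big).
\]
By \eqref{cover}, the middle term is supported where $\sigma\le\delta^2\tau$, so it is in $\cS(\delta^2\tau)$. With \eqref{visc}, we get $\Phi(X)\in\delta^2\mathbb X$.

For $0\le t\le1$ we have $g'\Pi/\tilde\Pi=g'$. Therefore \eqref{Qa}, \eqref{Qb} and Lemma \ref{lem.heat} give
\begin{equation}\label{defect}
\pa_tU-\nu\pa_y^2U-\pa_y\sum_i\varphi_i(\Theta_i+\hat G_i)=\pa_y\Big(g-\hat g+\sum_i(\varphi_i-\bar\omega_i)(G_i-\hat G_i)\Big).
\end{equation}
It is thus enough to find an approximate fixed point of $\Phi$.

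Let $X,X'\in\delta^2\mathbb X$ with $X'-X\in\delta^p\mathbb X$, $p\ge2$. Join them by the path $X+s\,\delta^{1-p}(X'-X)$, $0\le s\le\delta^{p-1}$, whose derivative lies in $\delta\mathbb X$. The estimates above then hold for the $s$-derivatives of $U$ and $a_i$, in the form required by Theorem \ref{thm.chain} (iii). Hence $\hat G_i'-\hat G_i\in\cS(\delta^{p+2}\mathsf m)$. By \eqref{visc},
\[
\Phi(X')-\Phi(X)\in\delta^{p+2}\mathbb X.
\]
So the iterate $X=\Phi^k(0)$ satisfies $\Phi(X)-X\in\delta^{2k+2}\mathbb X$. For $k$ large, \eqref{defect} is at most $\nu^{N+1}$ in $C^N$.

Let $u^\nu$ be $U\eone$ plus the sum of the fields $u'$ of all chains. These fields have disjoint supports, which do not meet $\{y\le y_0/10\}$. The empty cycles do not meet $[0,1]$. By Theorem \ref{thm.chain} (ii), $u^\nu$ solves \eqref{NS} on $[0,1]$ with a force supported in $\{0<y<h\}$ and bounded as in \eqref{main.1}.

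Finally, $u'\lesssim\eps\eta$ and $\pa_y(Q_a+Q_b)\lesssim\eta$. With Lemma \ref{lem.heat}, this gives
\[
u^\nu-U^*\eone\lesssim\delta^2\min\big(1,e^{(h-y)/y_0}\big).
\]
Now $0\le U^*\le1$, and $\int(1-U^*)^2\dd y$ is comparable to $h=h_0\nu^{1-\beta}+2\nu^\beta t$. This proves \eqref{main.1} and \eqref{main.2}. For $y\le y_0/10$ we have $u^\nu=U\eone$ and $\nu\pa_yU-\tau\lesssim\delta^2\tau$. This gives the wall friction in \eqref{main.3}. The dissipation in this sublayer alone is comparable to $\tau^2y_0/\nu=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.couette}]
In \eqref{target} replace $F_+$ by $F_-$, and take $h\equiv1$ in the original units. Then $U^*$ is steady and $\sigma=\tau-\nu\pa_yU^*$. The properties of $\sigma$ listed above, and \eqref{Ustar}, remain true. We start the chains at time $-1/\tau$ and never stop them. We take $\zeta=0$ for $t\le-1/(2\tau)$ and $\zeta=1$ for $t\ge0$. In Lemma \ref{lem.heat} both edges are treated as the edge $y=0$. All estimates in Theorem \ref{thm.chain} and Lemma \ref{lem.heat} are uniform in time, so the previous proof applies.
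\end{proof}

\appendix
\section{Estimate for heat equations}

\begin{proof}[Proof of Lemma \ref{lem.heat}]
We use wall units, and put $s=h-y$. With cutoffs, write $g=g_-+g_++g_0$, where the three terms are supported in $\{y\le3\}$, $\{0\le s\le3\}$ and $\{d\ge2\}$. With zero initial data, solve
\begin{align*}
(\pa_t-\pa_y^2)Q_-&=g_-\quad\text{for }0<y<6,&&\pa_yQ_-|_{y=0}=Q_-|_{y=6}=0,\\
(\pa_t+2\pa_s-\pa_s^2)Q_+&=g_+\quad\text{for }s<6,&&Q_+|_{s=6}=0.
\end{align*}
The second equation is the heat equation in the variables $(t,s)$. The barriers $36-y^2$ and $e^s$ give $Q_-\lesssim1$ and $Q_+\lesssim e^s$, uniformly in time. Away from the supports of $g_\pm$, local parabolic regularity gives the same bounds for all derivatives. At $y=0$ this uses even reflection.

Near these supports we multiply $Q_\pm$ by a cutoff and apply Duhamel's formula on the line over a unit time. The commutator terms are controlled by the previous step. For $\tilde g=(\eta\pa_y)^lg_\pm$ we have
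\[
\int_0^1\|\pa_y^2e^{t'\pa_y^2}\tilde g(t-t')\|_{L^\infty}\dd t'\lesssim\int_0^1\min(1/t',\eta^{-2})\dd t'\lesssim1,
\]
since $\log(1/\eta)\le R$. Hence $\pa_yQ_\pm\lesssim1$ and $(\eta\pa_y)^l\pa_y^2Q_\pm\lesssim1$. The bounds on time derivatives follow from the equation, because in wall units the time scale in the definition of $\cS$ is $T\tau\le\eta^2$.

Let $\zeta_-(y)$ and $\zeta_+(s)$ equal one up to $4$ and vanish beyond $5$. Set $Q_c=\zeta_-Q_-+\zeta_+Q_+$. Then $g'$ is $-g_0$ plus commutators supported in $\{4\le d\le5\}$, and all the stated bounds hold.
\end{proof}

\end{document}
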